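\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pre}{\mathrm{Pre}}
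\newcommand{\Man}{\mathbf{Man}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\sm}{\wedge}
\newcommand{\cotens}{\mathbin{\square}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\injdim}{inj.dim}

\begin{document}
\title{An algebraic model for rational equivariant spectra in any universe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$ and every $G$-universe $\cU$, we show that
rational $G$-spectra indexed on $\cU$ form the derived category of an explicit
abelian category $\cA(G,\cU)$. The trivial universe gives a classification of all
$\Z$-graded rational equivariant cohomology theories. With real coefficients the
equivalence is given by equivariant differential forms. We also determine when
$\cA(G,\cU)$ has finite injective dimension: this happens exactly when there is a
bound on the number of primes dividing $|H:K|$, for inclusions $K\subseteq H$ of
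finite index with $\cU^K=\cU^H$.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}
\section{Overview}

\subsection{Preamble}
Let $G$ be a compact Lie group. There is more than one kind of $G$-equivariant
cohomology theory. The most general theories are graded on the integers and satisfy
only the homotopy, exactness and wedge axioms. Bredon cohomology with an arbitrary
coefficient system is an example, as is the cohomology of the orbit space. At the
other extreme are the genuine theories, with suspension isomorphisms for all
representations. In between, one may ask for suspension isomorphisms for the
representations in a chosen universe $\cU$. Each choice has its own representing
category of $G$-spectra \cite{LMS}.

Greenlees and Shipley \cite{GS} proved that when $G$ is a torus and $\cU$ is
complete, the rationalization of this category is the derived category of an
explicit abelian category. In this paper we remove both hypotheses, and we
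determine how the homological complexity of the answer depends on $\cU$.

\subsection{Equivariant cohomology theories}
For the complete universe, Greenlees \cite{Gconj} conjectured that every compact Lie
group has an abelian model, of injective dimension equal to its rank. Models have been
constructed for finite groups \cite[Appendix A]{Tate}, for tori \cite{s1q,GS} and
for a range of small groups, including $SU(3)$ and $Sp(2)$ (see \cite{Sp2} and its
references). For general $G$ there are models for free spectra \cite{free,free2},
for toral spectra \cite{BGK} and for blocks with finite Weyl groups \cite{Weyl}.

Incomplete universes behave differently. Orbits need not be dualizable, and some of
the transfers and Burnside ring idempotents used to separate the subgroups are
missing. For finite groups, Barnes, Hill and K\k{e}dziorek \cite{BHK} found the
splitting of rational Mackey functors that survives. With Bohmann \cite{BBHK}, they
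calculated the global dimension for finite abelian groups, and announced an
algebraic model for rational incomplete spectra for finite groups. We do not know of
an earlier abelian model covering the incomplete universes of any group of positive
dimension. There is, however, an unstable model for the circle, due to Scull
\cite{Scull}.

\subsection{The classification theorem}
Let $k$ be $\Q$ or $\R$, and let $\Sp(G,\cU)$ be the $\infty$-category of $G$-spectra
indexed on $\cU$ with coefficients in $k$. In Section \ref{sec:model} we define a
graded Grothendieck abelian category $\cA(G,\cU)$. Its ingredients are the cohomology
rings of the classifying spaces of the identity components of Weyl groups, together
with the Euler classes of the representations in $\cU$.

\begin{thm}\label{thm:main}
For every compact Lie group $G$ and every $G$-universe $\cU$, and for $k=\Q$ or $\R$,
there is an equivalence of $k$-linear stable $\infty$-categories
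\[ \Sp(G,\cU)\simeq D(\cA(G,\cU)). \]
It takes each cell $G/H_+$ to the corresponding algebraic cell. When $k=\R$, it takes
the suspension spectrum of a closed $G$-manifold $X$ to an object formed from the
dual Cartan complexes of the fixed point manifolds $X^H$.
\end{thm}

Equivalently, combinatorial model categories presenting the two sides are connected
by a zig-zag of Quillen equivalences.

A model is most useful when its injective dimension is finite. For an incomplete
universe this may fail, and the criterion is arithmetic. Adapting a term from
\cite{BHK}, we call an inclusion $K\subseteq H$ of closed subgroups
\emph{inseparable} if it has finite index and $\cU^K=\cU^H$. Let $\omega(\cU)$ be the
supremum, over inseparable inclusions, of the number of distinct primes dividing
$|H:K|$.

\begin{thm}\label{thm:dim}
The category $\cA(G,\cU)$ has finite injective dimension if and only if
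$\omega(\cU)$ is finite. More precisely, there is a constant $a$, depending only on
$G$, such that
\[ \omega(\cU)-a\;\leq\; \injdim\cA(G,\cU)\;\leq\; a\,(\omega(\cU)+1). \]
\end{thm}

\begin{remark}
These theorems have limits. For the complete universe they give a model of finite
injective dimension, but they do not give the value predicted by Greenlees. We do
not treat smash products. The rational equivalence is obtained by descent and is less
explicit than the real one. Finally, Theorem \ref{thm:dim} concerns the category
$\cA(G,\cU)$, and makes no claim about other abelian categories with the same derived
category.
\end{remark}

\subsection{Applications}
The trivial universe gives a de Rham theorem for all equivariant cohomology theories.
In the statement, $\cN$ is the abelian category of Definition \ref{defn:N}, and $M_X$
is the object built from differential forms in Section \ref{sec:derham}.

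\begin{cor}\label{cor:derham}
Let $E_G^*$ be a $\Z$-graded $G$-equivariant cohomology theory represented by a
spectrum with real coefficients. There is a DG object $I_E$ of $\cN$ with
\[ E_G^*(X)\cong H^*\Hom_{\cN}(M_X,I_E), \]
naturally in the closed $G$-manifold $X$.
\end{cor}

When $\omega(\cU)$ is finite, injective resolutions in $\cA(G,\cU)$ give an Adams
spectral sequence with finitely many rows for maps between any two objects of
$\Sp(G,\cU)$. The condition is easy to test.

\begin{example}
(i) If $\cU$ is complete then $\omega(\cU)=0$.

(ii) If $\dim G>0$ and $\cU$ contains only finitely many irreducible representations,
then $\omega(\cU)=\infty$. Indeed, all sufficiently large finite subgroups of a given
circle in $G$ have the same fixed points in $\cU$.

(iii) Let $G$ be the circle, with characters $z^n$. For the universe generated by the
even characters, the only proper inseparable inclusions are $C_m\subset C_{2m}$ with
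$m$ odd, so $\omega=1$. For the universe generated by the odd characters, every
inclusion $C_2\subseteq C_{2m}$ is inseparable, so $\omega=\infty$.
\end{example}

\subsection{Outline of strategy}
We pass to algebra before inverting any representation sphere. There are four steps.
\begin{description}
\item[(1) Differential forms (Section \ref{sec:derham})]
The Cartan complex is strictly functorial in both the group and the manifold. The
complexes of the various fixed point sets therefore assemble into a DG object of an
abelian category $\cN$, with no higher homotopies.
\item[(2) The trivial universe (Section \ref{sec:naive})]
Orbits go to free objects of $\cN$. Koszul duality then shows that $D(\cN)$ is the
category of real $G$-spectra on the trivial universe.
\item[(3) Stabilization (Section \ref{sec:stable})]
Gaussian Thom forms identify suspension by a representation with an \emph{exact}
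functor on $\cN$. Spectra can therefore be constructed at the abelian level.
\item[(4) Descent (Section \ref{sec:descent})]
Before stabilization, the groups of maps between cells are finite dimensional. This
lets us descend from $\R$ to $\Q$.
\end{description}

\subsection{Relationship to other results}
The method of \cite{GS} is to express the sphere spectrum as a homotopy limit of formal
ring spectra. We do not decompose the sphere. Our category is closer to Greenlees's
\emph{torsion model} for tori \cite{s1q,tnq5}, which also records the Borel homology of
geometric fixed points; see also \cite{BGPW}. The principle of assembling a
$G$-spectrum from its geometric fixed points is developed in \cite{AMR,BBG}.

The Thom forms are those of Mathai and Quillen \cite{MQ}, and Step (4) adapts
Sullivan's proof that formality descends along field extensions
\cite[\S 12]{Sullivan}. The use of intervals in the subgroup lattice and of Frattini
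subgroups in Section \ref{sec:intervals} has a precedent in the treatment of finite
abelian groups in \cite{BBHK}.

\subsection{Conventions}\label{subsec:conventions}
Subgroups are closed, and $r$ is the rank of $G$. We write $H_e$ for the identity
component of $H$, $N(H)$ for its normalizer in $G$, and $W(H)=N(H)/H$. The preimage of
$W(H)_e$ in $N(H)$ is $\hat H=H\cdot N(H)_e$. Homology has coefficients in $k$, and
dimensions of representations are real dimensions.

If $\cA$ is a graded Grothendieck category, $D(\cA)$ is the $\infty$-category obtained
from its differential graded (DG) objects by inverting homology isomorphisms. It is
presented by the injective model structure, in which every object is cofibrant.

Spectra on the trivial universe form the category $\Sp(G)$ of functors
$\cO_G^{op}\to D(k)$, where $\cO_G$ is the topological orbit category. A $G$-space $X$
gives the object $C(X)\colon G/H\mapsto C_*(X^H)$. Given $\cU$, we fix a sequence
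$V_1,V_2,\ldots$ which lists the complexifications of its irreducible summands, each
infinitely often. As in \cite{LMS}, an object of $\Sp(G,\cU)$ is a sequence $Z_n$ in
$\Sp(G)$ with equivalences $Z_n\simeq\Omega^{V_{n+1}}Z_{n+1}$. We put
\[ u_n(H)=\dim\,(V_1\oplus\cdots\oplus V_n)^H . \]

\subsection{Organization of the paper}
Section \ref{sec:model} defines the model. Part 2 proves Theorem \ref{thm:main}.
Part 3 proves Theorem \ref{thm:dim}, and depends only on Section \ref{sec:model}.

\section{The algebraic model}\label{sec:model}

\subsection{Flags of subgroups}
A \emph{flag} is a chain $\sigma=(H_0\subseteq\cdots\subseteq H_n)$ of subgroups. Put
\[ N(\sigma)=\bigcap_iN(H_i),\qquad W(\sigma)=N(\sigma)/H_0,\qquad
R_\sigma=H^*(BW(\sigma)_e), \]
and let $C_\sigma$ be the coalgebra dual to the polynomial ring $R_\sigma$. A subflag
$\tau$ of $\sigma$ gives a homomorphism $W(\sigma)\to W(\tau)$, and hence a ring map
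$R_\tau\to R_\sigma$. These maps are compatible with composition and with conjugation.

\begin{lemma}\label{lem:flags}
\begin{enumerate}[(i)]
\item The map $W(\sigma)_e\to W(H_n)_e$ is onto, and $R_\sigma$ is free over $R_{H_n}$.
\item If $\sigma'=(H_0,\ldots,H_i)$ and $\sigma''=(H_i,\ldots,H_n)$, then
$R_{\sigma'}\otimes_{R_{H_i}}R_{\sigma''}\to R_\sigma$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie algebra of $W(H)$ is $(\mathfrak g/\mathfrak h)^H$, which is a quotient of
$\mathfrak g^H$. Hence the identity component of the centralizer of $H$ maps onto
$W(H)_e$. The centralizer of $H_n$ lies in $N(\sigma)$, and this gives surjectivity.

The other statements may be checked over $\R$, where the cohomology of a classifying
space is the ring of invariant polynomials. For a surjection $L\to L'$ of compact
connected groups we have a sum of ideals $\mathfrak l=\mathfrak n\oplus\mathfrak l'$,
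and so $H^*(BL)=S(\mathfrak n^*)^{\mathfrak n}\otimes H^*(BL')$. This gives freeness.

For (ii), note that $W(\sigma)$ is the preimage in $W(\sigma')$ of the subgroup
$W(\sigma'')$ of $W(H_i)$. The surjections $W(\sigma')_e\to W(H_i)_e$ and
$W(\sigma)_e\to W(\sigma'')_e$ therefore have the same ideal $\mathfrak n$, and both
sides are $S(\mathfrak n^*)^{\mathfrak n}\otimes R_{\sigma''}$.
\end{proof}

\subsection{The category for the trivial universe}
A graded $R_\sigma$-module is \emph{torsion} if each element is killed by a power of the
augmentation ideal. Torsion modules are the same as $C_\sigma$-comodules.

A \emph{torsion family} $P$ consists of a torsion $R_H$-module $P(H)$ for each subgroup
$H$, and semilinear isomorphisms $c_g\colon P(H)\to P(gHg^{-1})$. We require that
$c_{gg'}=c_gc_{g'}$, and that $c_g$ is the identity on $P(H)$ for $g\in\hat H$. The
category $\cT$ of torsion families is the product, over conjugacy classes, of the
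categories of torsion modules over the twisted group rings $R_H[\pi_0W(H)]$. It has
injective dimension at most $r$.

For a flag $\sigma$ with last term $H$, we form the cotensor product
\[ P(\sigma)=C_\sigma\cotens_{C_H}P(H). \]
By Lemma \ref{lem:flags}(i), this is exact in $P$ and preserves sums. Define
$T\colon\cT\to\cT$ by
\[ TP(K)=\Big(\bigoplus_{H\supseteq K}P(K,H)\Big)_{\hat K}. \]
Here the abstract group $\hat K$ acts by conjugation, and we take coinvariants. The
stabilizer of a summand acts on it through a finite group, because $N(K,H)_e$ acts
trivially. Hence $T$ is exact and preserves sums.

\begin{lemma}
The functor $T$ is a monad. Its unit is the inclusion of the summand $H=K$, and its
multiplication is induced by the maps $P(L,K,H)\to P(L,H)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:flags}(ii) gives $C_{L,K}\cotens_{C_K}P(K,H)=P(L,K,H)$. Thus $T^2P(L)$ is
obtained from the sum of these modules by taking coinvariants, first for the groups
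$\hat K$ and then for $\hat L$.

The first operation is redundant. Indeed, $\hat K=K\cdot N(L,K)_e$ by Lemma
\ref{lem:flags}(i). The group $K$ acts trivially on $\bigoplus_HP(K,H)$, while
$N(L,K)_e$ lies in $\hat L$ and acts trivially on $C_{L,K}$. Repeating this argument,
\[ T^nP(L)=\Big(\bigoplus_{L=H_0\subseteq\cdots\subseteq H_n}
P(H_0,\ldots,H_n)\Big)_{\hat L}. \]
The monad axioms now follow from the identities for deleting and repeating the terms of
a flag.
\end{proof}

\begin{defn}\label{defn:N}
Let $\cN$ be the category of $T$-algebras. An object is a torsion family $M$ with
$R_K$-linear maps
\[ \mu_{K,H}\colon M(K,H)\lra M(K)\qquad (K\subseteq H). \]
These are compatible with conjugation, $\mu_{K,K}$ is the identity, and the two induced
maps $M(L,K,H)\to M(L)$ agree.
\end{defn}

Since $T$ is exact and preserves sums, $\cN$ is a Grothendieck category. Its kernels and
colimits are formed one subgroup at a time.

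\subsection{Suspension and algebraic spectra}
Let $V$ be a unitary representation of $G$. For $K\subseteq H$, the representation
$V^K/V^H$ of $W(K,H)$ has an Euler class $e(V^K/V^H)\in R_{K,H}$. Define
$\Sigma^V\colon\cN\to\cN$ by
\[ (\Sigma^VM)(H)=\Sigma^{\dim V^H}M(H),\qquad
\mu^{\Sigma^VM}_{K,H}(x)=\mu^M_{K,H}\big(e(V^K/V^H)\,x\big). \]
Associativity follows from the Whitney formula. The functor $\Sigma^V$ is exact and
preserves sums.

An \emph{algebraic prespectrum} is a sequence $M_0,M_1,\ldots$ in $\cN$ with maps
$\Sigma^{V_{n+1}}M_n\to M_{n+1}$. These form a Grothendieck category $\cP$. The analogue
of geometric fixed points is the functor
\[ \phi\colon\cP\lra\cT,\qquad \phi M(H)=\colim_n\Sigma^{-u_n(H)}M_n(H), \]
which is exact and preserves sums.

\begin{defn}
The category $\cA(G,\cU)$ is the Gabriel quotient of $\cP$ by the localizing subcategory
of objects $M$ with $\phi M=0$. We write $q\colon\cP\to\cA(G,\cU)$ for the quotient functor.
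\end{defn}

Thus $\cA(G,\cU)$ is a Grothendieck category, $q$ is exact and has a fully faithful
right adjoint, and $\phi$ induces a faithful exact functor on $\cA(G,\cU)$. Evaluation at
level $n$ has an exact left adjoint $F_n\colon\cN\to\cP$, and $qF_0$ is the algebraic
suspension spectrum functor.

\begin{example}
If $G$ is finite, $\cN$ is the category of graded coefficient systems.

If $G$ is the circle, an object of $\cN$ consists of a graded vector space $M(G)$, torsion
$k[c]$-modules $M(C_n)$, and compatible maps
\[ H_*(B(G/C_n))\otimes M(G)\lra M(C_n),\qquad M(C_n)\lra M(C_m)\quad (m\mid n). \]
Let $j\neq0$. Suspension by $z^j$ multiplies the first map by a non-zero multiple of $c$
if $n\mid j$. It does the same to the second map if $m\mid j$ and $n\nmid j$.
\end{example}

\subsection{Connection with topology}
Let $P_H$ be the torsion family with $P_H(H')=k[\pi_0((G/H)^{H'})]$ if $H'$ is conjugate
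to $H$, and $P_H(H')=0$ otherwise. The \emph{algebraic cell} is the free algebra
$B_H=TP_H$, or its image $qF_0B_H$ in $\cA(G,\cU)$.

\begin{lemma}\label{lem:generators}
There is a natural equivalence $\RHom_{\cN}(B_H,M)\simeq\RHom_{R_H}(k,M(H))$, and this
complex is acyclic only if $M(H)$ is. The objects $B_H$ are compact generators of $D(\cN)$.
\end{lemma}

\begin{proof}
The free and forgetful functors are exact, so they remain adjoint on derived categories.
The module $P_H(H)=k[\pi_0W(H)]$ is induced from the $R_H$-module $k$. Finally, the
derived category of torsion $R_H$-modules is the localizing subcategory of $D(R_H)$
generated by the compact object $k$ \cite{free,GS}.
\end{proof}

\begin{lemma}\label{lem:orbits}
The inclusions of fixed point sets induce an isomorphism of $R_K$-modules
\[ B_H(K)\cong H_*^{W(K)_e}((G/H)^K), \]
where the right hand side is Borel homology.
\end{lemma}

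\begin{proof}
Put $X=G/H$. As a set, $X^K$ is the disjoint union of the sets $X^{H'}$, over the
conjugates $H'$ of $H$ which contain $K$. The tangent space to $X^K$ at a point of
$X^{H'}$ is $(\mathfrak g/\mathfrak h')^K$, a quotient of $\mathfrak g^K$. The orbits of
$W(K)_e$ on $X^K$ are therefore open, and
\[ X^K=\coprod_{H'}W(K)_e\times_{Q(H')}X^{H'} . \]
Here $H'$ runs through representatives of the $\hat K$-orbits, and $Q(H')$ is the
stabilizer of $H'$ in $W(K)_e$.

The identity component of $Q(H')$ is $W(K,H')_e$. It acts on $X^{H'}\cong W(H')$ through
its surjection onto $W(H')_e$, so its Borel homology is
$C_{K,H'}\cotens_{C_{H'}}k[\pi_0X^{H'}]=P_H(K,H')$. Taking coinvariants for
$\pi_0Q(H')$ and summing over $H'$ gives $TP_H(K)$.
\end{proof}

\part{From $G$-spectra to algebra}

\section{The de Rham functor}\label{sec:derham}
In this section and the next, $k=\R$.

\subsection{Cartan complexes}
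Suppose a compact connected Lie group $L$ acts on a manifold $Y$. The Cartan complex
\[ \Omega_L(Y)=(S(\mathfrak l^*)\otimes\Omega(Y))^L \]
is a DG algebra over $S(\mathfrak l^*)^L=H^*(BL)$. It is strictly functorial in the pair
$(L,Y)$, and inner automorphisms of the pair act as the identity. We use two classical
facts.
\begin{enumerate}
\item[(C1)] \emph{The equivariant de Rham theorem} \cite{Cartan,GuSt}. Chern--Weil maps and
integration give a zig-zag of quasi-isomorphisms, natural in $Y$, between $\Omega_L(Y)$ and
the cochains on $EL\times_LY$. The map $H^*(BL)\to\Omega_L(Y)$ is a multiplicative model
for the projection to $BL$. In cohomology, the identification is also natural in $L$.
\item[(C2)] \emph{Koszul duality.} If $H^*(Y)$ is finite dimensional, evaluation at
$0\in\mathfrak l$ induces a quasi-isomorphism
$\R\otimes^{\mathbb L}_{H^*(BL)}\Omega_L(Y)\to\Omega(Y)$. In view of (C1), this is the
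Eilenberg--Moore theorem \cite{EM} for $Y\to EL\times_LY\to BL$.
\end{enumerate}
If $L$ acts through a quotient $L'$, the decomposition
$\mathfrak l=\mathfrak n\oplus\mathfrak l'$ gives an isomorphism of complexes
\begin{equation}\label{eq:inflation}
H^*(BL)\otimes_{H^*(BL')}\Omega_{L'}(Y)\cong\Omega_L(Y).
\end{equation}

\subsection{Assembling the fixed point sets}
Let $\Man$ be the ordinary category whose objects are the products of closed $G$-manifolds
with trivial representations, and whose morphisms are smooth $G$-maps. For $X$ in $\Man$,
put
\[ M_X(H)=\Omega_{W(H)_e}(X^H)^\vee, \]
the degreewise linear dual. This $R_H$-module is bounded below, and hence torsion.
Conjugation makes $M_X$ a DG torsion family: an element of $H$ acts trivially on the pair
$(W(H)_e,X^H)$, and an element of $N(H)_e$ acts by an inner automorphism.

By \eqref{eq:inflation}, if $\sigma$ has last term $H$ then
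\[ M_X(\sigma)=\Omega_{W(\sigma)_e}(X^H)^\vee . \]
Let $\mu_{K,H}$ be dual to restriction along $(W(K,H)_e,X^H)\to(W(K)_e,X^K)$. The two
maps $M_X(L,K,H)\to M_X(L)$ agree, since each is dual to restriction along
$(W(L,K,H)_e,X^H)\to(W(L)_e,X^L)$. Thus $X\mapsto M_X$ is a functor from $\Man$ to DG
objects of $\cN$.

\begin{prop}\label{prop:Psi}
There is an $\R$-linear colimit-preserving functor $\Psi\colon\Sp(G)\to D(\cN)$ with an
equivalence $\Psi C(X)\simeq M_X$, natural for $X$ in $\Man$.
\end{prop}

\begin{proof}
The localization of $\Man$ at the projections $X\times\R\to X$ has as its mapping spaces
the simplicial sets of smooth $G$-maps $X\times\Delta^\bullet\to Y$, where
$\Delta^n\cong\R^n$ is the extended simplex. By equivariant smooth approximation, it is
therefore a full subcategory of the $\infty$-category of $G$-spaces. It contains $\cO_G$.

By (C1), $X\mapsto M_X$ inverts the projections, so it is defined on this subcategory.
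Let $\Psi$ be the $\R$-linear colimit-preserving extension of its restriction to $\cO_G$.
Then $\Psi C$ is a left Kan extension from $\cO_G$. There is thus a natural map
$\Psi C(X)\to M_X$, which is an equivalence for orbits.

Now evaluate at a subgroup $H$, and retain only the underlying complex. This operation
preserves colimits. By (C1), and since the homology is finite dimensional in each degree,
$M_X(H)$ is naturally equivalent to the chains on $EW(H)_e\times_{W(H)_e}X^H$. As a functor
of the $G$-space $X$, this preserves homotopy colimits, so it is the left Kan extension of
its restriction to $\cO_G$. Hence $\Psi C(X)(H)\to M_X(H)$ is an equivalence.
\end{proof}

\section{The trivial universe}\label{sec:naive}

\begin{lemma}\label{lem:formal}
There is a homology isomorphism $B_H\to M_{G/H}$ which induces the isomorphisms of Lemma
\ref{lem:orbits}.
\end{lemma}

\begin{proof}
The degree $0$ part of $M_{G/H}(H)$ is dual to the space of $W(H)_e$-invariant functions
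on $W(H)$, so it is $P_H(H)$. As this is the lowest degree, it is killed by the differential
and by the augmentation ideal. We obtain a map $P_H\to M_{G/H}$ of DG torsion families,
and hence a map $B_H\to M_{G/H}$. On the summand $P_H(K,H')$ this is induced by the
inclusion $(G/H)^{H'}\subseteq(G/H)^K$. In homology it is therefore the map of Lemma
\ref{lem:orbits}.
\end{proof}

\begin{thm}\label{thm:naive}
The functor $\Psi\colon\Sp(G)\to D(\cN)$ is an equivalence.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:formal} and \ref{lem:generators}, $\Psi$ takes the compact generators
$C(G/H)$ to compact generators. It remains to show that it is fully faithful on them.
The same lemmas and the dual of (C2) give equivalences
\begin{equation}\label{eq:koszul}
\RHom_{\cN}(M_{G/H},M_X)\simeq\RHom_{R_H}(\R,M_X(H))\simeq\Omega(X^H)^\vee\simeq C_*(X^H),
\end{equation}
natural for $X$ in $\Man$. When $X=G/H$, they take the identity map to the class of the
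identity coset.

Now $C_*(X^H)$ is the complex of chains on the space of $G$-maps $G/H\to X$. By the Yoneda
lemma, the map $C_*(X^H)\to\RHom_{\cN}(M_{G/H},M_X)$ induced by $\Psi$ is inverse to
\eqref{eq:koszul}.
\end{proof}

Corollary \ref{cor:derham} follows, on taking $I_E$ to be a fibrant representative of
$\Psi(E)$.

\section{Stabilization}\label{sec:stable}

\subsection{Thom forms}

\begin{prop}\label{prop:thom}
Let $k=\R$. For each unitary representation $V$, there is an equivalence of $\R$-linear
functors $\Psi(S^V\sm-)\simeq\Sigma^V\Psi$.
\end{prop}

\begin{proof}
To a unitary representation $V'$ of a compact group, Mathai and Quillen \cite{MQ} attach a
closed equivariant form $\theta_{V'}$ which represents the Thom class. It is natural in the
group and for unitary isomorphisms, and it satisfies
\[ \theta_{V'\oplus V''}=\theta_{V'}\wedge\theta_{V''},\qquad \theta_{V'}|_0=e(V') \]
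as identities of forms. Its coefficients are polynomials times a Gaussian. It therefore
extends to a smooth form on $S^{V'}$ which vanishes at infinity.

For $X$ in $\Man$, consider the $R_H$-linear chain maps
\[ \Omega_{W(H)_e}(X^H)\lra\Omega_{W(H)_e}(S^{V^H}\times X^H),\qquad
\alpha\longmapsto\theta_{V^H}\wedge\alpha . \]
By the Thom isomorphism, each is a quasi-isomorphism, up to a shift, to the kernel of
restriction to $\{\infty\}\times X^H$. They are compatible with conjugation.

If $K\subseteq H$, then $V^K\cong V^H\oplus V^K/V^H$ as a representation of $W(K,H)$. The
restriction of $\theta_{V^K}$ to this group and to $S^{V^H}$ is thus exactly
$e(V^K/V^H)\theta_{V^H}$. This says that the dual maps form a morphism
\[ M_{S^V\times X}/M_{\{\infty\}\times X}\lra\Sigma^VM_X \]
of DG objects of $\cN$. It is a homology isomorphism, and is natural in $X$.

By Proposition \ref{prop:Psi}, its source is $\Psi(S^V\sm C(X))$. The two functors in the
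statement therefore agree on $\cO_G$. Both are $\R$-linear and preserve colimits, so they
are equivalent.
\end{proof}

\subsection{Prespectra}
Let $\cD$ be a presentable stable $\infty$-category with colimit-preserving endofunctors
$S_1,S_2,\ldots$. Write $\Pre(\cD)$ for the $\infty$-category of sequences $Z_n$ with maps
$S_{n+1}Z_n\to Z_{n+1}$. Evaluation at level $n$ has a fully faithful left adjoint $F_n$.
We have $(F_nZ)_m=S_m\cdots S_{n+1}Z$ for $m\geq n$, and $(F_nZ)_m=0$ for $m<n$.

Let $\cK$ be the localizing subcategory generated by the cofibres of the maps
\[ \lambda\colon F_{n+1}S_{n+1}Z\lra F_nZ . \]
Its right orthogonal consists of the \emph{spectra}, meaning the prespectra whose adjoint
structure maps are equivalences. The category of spectra is therefore $\Pre(\cD)/\cK$.

We apply this to $\Sp(G)$ with $S_n=S^{V_n}\sm-$, and to $D(\cN)$ with $S_n=\Sigma^{V_n}$.
The natural functor $D(\cP)\to\Pre(D(\cN))$ preserves sums, and commutes with $F_n$ and with
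evaluation. It is thus fully faithful on the compact generators $F_nB_H$, and takes them to
compact generators. Hence it is an equivalence. For $k=\R$, Theorem \ref{thm:naive} and
Proposition \ref{prop:thom} now give an equivalence
\begin{equation}\label{eq:pre}
\Pre(\Sp(G))\simeq D(\cP),
\end{equation}
which preserves $\cK$.

\begin{lemma}\label{lem:compact}
For $k=\Q$ or $\R$, the objects $\Sigma^VB_H$ are compact in $D(\cN)$.
\end{lemma}

\begin{proof}
Over $\R$ they correspond to the finite complexes $S^V\sm G/H_+$. For rational objects $M$
and $M'$, the complex $\RHom(M,M')$ is a retract of $\RHom(M\otimes\R,M'\otimes\R)$,
naturally in $M'$. Hence $M$ is compact if $M\otimes\R$ is.
\end{proof}

\subsection{Spectra}

\begin{prop}\label{prop:quotient}
For $k=\Q$ or $\R$, the subcategory $\cK$ of $D(\cP)$ consists of the objects $M$ for which
$\phi M$ is acyclic. Consequently $D(\cP)/\cK\simeq D(\cA(G,\cU))$.
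\end{prop}

\begin{proof}
Each map $\lambda$ is an equivalence in all large levels, so $\phi$ annihilates $\cK$. For
the converse, it suffices to show that $\phi M\not\simeq0$ if $M$ is a non-zero spectrum.
By Lemma \ref{lem:compact}, sums of spectra are spectra. Thus, if $M$ is a rational spectrum,
$M\otimes\R$ is a real spectrum, and we may assume that $k=\R$.

Let $Z$ correspond to $M$ under \eqref{eq:pre}. Closed subgroups satisfy the descending chain
condition, so there is a minimal $H$ with $Z_n(G/H)\not\simeq0$ for some $n$. For any $V$,
the complex $S^V\sm G/H_+$ is obtained from $S^{V^H}\sm G/H_+$ by attaching cells $G/K$ with
$K$ a proper subgroup of $H$. Every $Z_m$ vanishes on these cells. Since $Z$ is a spectrum,
it follows that each structure map $S^{V_{m+1}}\sm Z_m\to Z_{m+1}$ is an equivalence at $G/H$.

By Lemma \ref{lem:generators}, each structure map of $M$ is then a homology isomorphism at
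$H$. Hence $\phi M(H)$ is equivalent to a shift of $M_n(H)$, which is not acyclic.

For the last statement, $q$ has a fully faithful right adjoint, and this remains true for DG
objects. The category of DG objects of $\cA(G,\cU)$ is therefore a localization of that of
$\cP$. Since $q$ is exact, $D(\cA(G,\cU))$ is the localization at the maps $f$ for which $qf$
is a homology isomorphism. These are the maps for which $\phi f$ is a homology isomorphism.
\end{proof}

Together with \eqref{eq:pre}, this proves Theorem \ref{thm:main} for $k=\R$. The suspension
spectrum of $X$ corresponds to $qF_0M_X$.

\section{Descent to the rationals}\label{sec:descent}
In this section $k=\Q$. We need a standard fact.

\begin{lemma}\label{lem:torsor}
A torsor $I$ under a pro-unipotent affine group scheme $\Gamma$ over $\Q$ has a rational point.
\end{lemma}

\begin{proof}
Consider pairs $(I',\Gamma')$, where $\Gamma'\subseteq\Gamma$ is a closed subgroup and
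$I'\subseteq I$ is a closed subscheme which is a $\Gamma'$-torsor. Since $I$ is affine, the
intersection of a descending chain of these is non-empty. There is therefore a minimal pair.

If $\Gamma'\neq1$, it maps onto the additive group. The induced torsor under the additive group
has a rational point, and the preimage of this point gives a smaller pair. Hence $\Gamma'=1$,
and $I'$ is a rational point.
\end{proof}

\begin{prop}\label{prop:descent}
There is a $\Q$-linear equivalence $\Pre(\Sp(G))\simeq D(\cP)$ which takes $F_nC(G/H)$ to
$F_nB_H$ for all $n$ and $H$.
\end{prop}

\begin{proof}
Let $\cE$ and $\cE'$ be minimal $A_\infty$-models for the full subcategories on these two sets
of compact generators. We label the objects of both by pairs $(n,H)$. By Morita theory
\cite{Keller}, it suffices to find an $A_\infty$-isomorphism $\cE\to\cE'$ which is the identity
on objects. Maps out of compact objects commute with extension of scalars. Hence \eqref{eq:pre}
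and Lemma \ref{lem:formal} give such an isomorphism $f\colon\cE\otimes\R\to\cE'\otimes\R$.

\emph{Step 1: the linear term of $f$.}
Consider maps from $(n,H)$ to $(m,K)$. If $n<m$ there are none on either side. Otherwise put
$V=V_{m+1}\oplus\cdots\oplus V_n$, $L=W(H)_e$ and $Y=(S^V\sm G/K_+)^H$. By Lemmas
\ref{lem:generators} and \ref{lem:orbits} and the Thom isomorphism, the graded vector spaces of
maps in $\cE$ and $\cE'$ are
\[ \widetilde H_*(Y)\qquad\mbox{and}\qquad
\Ext^{*,*}_{R_H}(\Q,\widetilde H^{L}_*(Y)) \]
respectively. The first is finite dimensional. So is the second, because $f$ exists.

These are the abutment and the $E^2$-term of the rational Eilenberg--Moore spectral sequence for
the Borel construction on $Y$. Give the first the resulting finite filtration, and filter the
second by Ext degree.

By (C1), the real spectral sequence is the algebraic spectral sequence for
$\RHom_{R_H}(\R,M)$, where $M$ is the reduced dual Cartan complex of $Y$. The maps of Lemma
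\ref{lem:formal} and Proposition \ref{prop:thom} connect $M$ to $H_*(M)$ by quasi-isomorphisms of
$R_H$-modules, inducing the identity in homology. The spectral sequence therefore collapses over
$\R$, and hence over $\Q$. The equality $E^\infty=E^2$ is a \emph{rational} isomorphism
$\epsilon$ between the two associated graded spaces.

By \eqref{eq:koszul}, the linear term of $f$ is the Eilenberg--Moore isomorphism followed by the
map induced by these same quasi-isomorphisms. It therefore preserves the filtrations and induces
$\epsilon\otimes\R$.

\emph{Step 2: a torsor.}
For a commutative $\Q$-algebra $A$, let $I(A)$ be the set of $A_\infty$-isomorphisms
$\cE\otimes A\to\cE'\otimes A$ which are the identity on objects, and whose linear terms preserve
the filtrations and induce $\epsilon$. We do not require strict unitality. Let $\Gamma(A)$ be the
corresponding group of automorphisms of $\cE\otimes A$, with the identity in place of $\epsilon$.

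The components of an $A_\infty$-functor are multilinear maps between finite dimensional spaces,
subject to polynomial equations. Thus $I$ and $\Gamma$ are affine schemes over $\Q$. By Step 1 we
have $f\in I(\R)$, so $I$ is non-empty and is a $\Gamma$-torsor.

Restricting to finitely many objects, and to components of bounded arity, maps $\Gamma$ to a
unipotent algebraic group. These maps are jointly injective, so $\Gamma$ is pro-unipotent. Lemma
\ref{lem:torsor} now gives a point of $I(\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $k=\Q$]
The essential image of $F_n$ is the localizing subcategory generated by the objects labelled
$(n,H)$. It is therefore preserved by the equivalence of Proposition \ref{prop:descent}.

The map $\lambda\colon F_{n+1}S_{n+1}Z\to F_nZ$ is a counit of adjunction, so it is the universal
map to $F_nZ$ from an object in the image of $F_{n+1}$. The equivalence thus preserves the class of
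maps $\lambda$, and hence preserves $\cK$. Passing to quotients and using Proposition
\ref{prop:quotient} gives $\Sp(G,\cU)\simeq D(\cA(G,\cU))$.
\end{proof}

\part{Algebra}

We now prove Theorem \ref{thm:dim}. We write $\cA=\cA(G,\cU)$, and $k$ may be $\Q$ or $\R$.

\section{Reduction to inseparable inclusions}\label{sec:reduction}

\subsection{The inseparable part of the monad}
A subgroup $H$ has only finitely many subgroups $K$ of finite index. Each is normalized by
$N(H)_e$. Hence $R_{K,H}=R_H$ and $P(K,H)=P(H)$ for such $K$. Since $W(K,H)$ is a subgroup of
$W(K)$, the ring $R_H$ is finite over $R_K$.

Let $S$ be the summand of $T$ indexed by the inseparable inclusions. Given
$L\subseteq K\subseteq H$, the inclusion $L\subseteq H$ is inseparable if and only if the other
two are. Thus $S$ is both a submonad and a quotient monad of $T$. Let $\cB$ be the category of
$S$-algebras. It is the product of categories $\cB_d$ for $0\leq d\leq\dim G$, where the objects
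of $\cB_d$ are concentrated on subgroups of dimension $d$.

Suspension by $V_n$ does not alter $\mu_{K,H}$ when $K\subseteq H$ is inseparable. Hence $\phi$
lifts to an exact, sum-preserving functor $\cA\to\cB$. We write $\phi_d\colon\cA\to\cB_d$ for its
components, and $\rho_d$ for the right adjoint of $\phi_d$. The functor $\rho_d$ preserves
injectives.

\begin{lemma}\label{lem:rho}
If $B$ is injective in $\cB_d$, then $\phi_j\rho_dB=0$ for $j<d$, and the counit
$\phi_d\rho_dB\to B$ is an isomorphism.
\end{lemma}

\begin{proof}
An injective is a retract of the cofree algebra on its underlying family. It therefore suffices to
treat the cofree $S$-algebra $B$ on a torsion family $J$ concentrated in dimension $d$.

In this case $\rho_dB=qM$, where the prespectrum $M$ represents $\Hom_{\cT}(\phi(-),J)$. Testing on
the objects $F_nTP$ gives
\[ \Hom_{\cT}(P,M_n)=\Hom_{\cT}(TP,\Sigma^{u_n}J). \]
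Take $P$ concentrated on the conjugacy class of $H$. If $\dim H<d$, we find that $M_n(H)=0$. If
$\dim H=d$, only the subgroups $K$ of finite index in $H$ contribute, and
\[ M_n(H)=\Big(\bigoplus_{K}\Sigma^{u_n(K)}\Hom_{R_K}(R_H,J(K))\Big)^{H}. \]
The $K$-component of an element $x$ takes $y\in R_H$ to the image of $\mu_{K,H}(yx)$ in $J(K)$. By
the definition of suspension, the structure map of $M$ therefore multiplies the $K$-component by
$e(V_{n+1}^K/V_{n+1}^H)$.

If $K\subseteq H$ is inseparable, this class is always $1$. Otherwise it has positive codegree for
infinitely many $n$. The $R_H$-module $\Hom_{R_K}(R_H,J(K))$ is torsion, so in that case the summand
disappears in the colimit. Since $H$ acts through a finite group, we conclude that
\[ \phi M(H)=\Big(\bigoplus_{K\subseteq H\ \mathrm{inseparable}}
\Hom_{R_K}(R_H,J(K))\Big)^H . \]
The same calculation with $S$ in place of $T$ shows that the right hand side is $B(H)$, and that this
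identification is the counit.
\end{proof}

\subsection{Comparison of injective dimensions}

\begin{prop}\label{prop:compare}
We have $\injdim\cB\leq\injdim\cA\leq(\dim G+1)(\injdim\cB+1)$.
\end{prop}

\begin{proof}
The quotient map $T\to S$ makes an $S$-algebra into a $T$-algebra. Composing with $qF_0$ gives an
exact functor $\iota\colon\cB\to\cA$ with $\phi\iota\cong\mathrm{id}$. Thus $\Ext^*_{\cB}(B,B')$ is a
retract of $\Ext^*_{\cA}(\iota B,\iota B')$, and the first inequality follows.

For the second, suppose that $\injdim\cB=s$ is finite. Let $M$ be an object of $\cA$ with
$\phi_jM=0$ for $j<d$. For each $j\geq d$, embed $\phi_jM$ in an injective $B_j$ of $\cB_j$. The
adjoint map
\[ M\lra\bigoplus_{j\geq d}\rho_jB_j \]
has injective target. It is a monomorphism, because $\phi$ is faithful and exact. By Lemma
\ref{lem:rho}, its cokernel $M'$ has $\phi_jM'=0$ for $j<d$, and $\phi_dM'=B_d/\phi_dM$.

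Repeat the construction, taking the successive objects $B_d$ from an injective resolution of
$\phi_dM$ of length at most $s$. After $s+1$ steps, the cokernel is also annihilated by $\phi_d$.
Doing this for $d=0,\ldots,\dim G$ in turn, we resolve any object by at most $(\dim G+1)(s+1)$
injectives.
\end{proof}

\section{Intervals of subgroups}\label{sec:intervals}

\subsection{Ext groups and intervals}
For an inseparable inclusion $K\subseteq H$, let $\Delta(K,H)$ be the following chain complex. Its
basis in degree $j$ is the set of strict flags $K=H_0\subset\cdots\subset H_j=H$, and its
differential is the alternating sum of the deletions of inner terms. For $K\neq H$, this is the
reduced chain complex of the open interval between $K$ and $H$, shifted up by $2$.

\begin{prop}\label{prop:intervals}
\begin{enumerate}[(i)]
\item If $H_j\Delta(K,H)=0$ for all $j>t$ and all inseparable $K\subseteq H$, then
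$\injdim\cB\leq t+r$.
\item If $H_m\Delta(K,H)\neq0$ for an inseparable inclusion, and $N(K,H)$ acts trivially on it, then
$\injdim\cB\geq m$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $S=\mathrm{id}\oplus\bar S$, where $\bar S$ is indexed by the proper inclusions. Call an object
of $\cB$ \emph{atomic} if it is concentrated on one conjugacy class. The action of $\bar S$ on an
atomic object is zero, and any torsion family concentrated on one class defines an atomic object.

The structure maps go from larger to smaller subgroups. Hence an object concentrated on finitely
many classes has a finite filtration with atomic quotients.

Let $P$ be atomic at the class of $H$. Its normalized bar resolution has terms $S\bar S^jP$. The free
and forgetful functors are exact, so for any $M$ we obtain a first quadrant spectral sequence
\[ E_1^{j,s}=\Ext^s_{\cT}(\bar S^jP,M)\Longrightarrow\Ext^{j+s}_{\cB}(P,M). \]
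Suppose that $M$ is atomic at the class of $K$. Then the two outer faces contribute nothing to $d_1$,
which is induced by the differential of the complex
\[ \bar S^{\bullet}P(K)=\Big(\bigoplus_{H'}P(H')\otimes\Delta_\bullet(K,H')\Big)_{\hat K}. \]
The sum is over the conjugates $H'$ of $H$ with $K\subseteq H'$ inseparable. The group $N(K,H')$ acts
on $\Delta(K,H')$ through a finite group. This complex therefore splits equivariantly as the sum of
its homology and a contractible complex. It follows that
\begin{equation}\label{eq:E2}
E_2^{j,s}=\Ext_{\cT}^s(Q_j,M),\qquad
Q_j(K)=\Big(\bigoplus_{H'}P(H')\otimes H_j\Delta(K,H')\Big)_{\hat K},
\end{equation}
where $Q_j$ is concentrated on the class of $K$.

(i) By \eqref{eq:E2}, $\Ext^n_{\cB}(P,M)=0$ for $n>t+r$ when $P$ and $M$ are atomic. For general $M$,
the $E_1$-term involves only the values of $M$ on subgroups of finite index in conjugates of $H$. These
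values form a subobject concentrated on finitely many classes. The vanishing therefore holds for all
$M$.

The objects $SP$ with $P$ atomic generate $\cB$. Each quotient $Q$ of one of them is concentrated on
finitely many classes, so $\Ext^{t+r+1}_{\cB}(Q,M)=0$ for all $M$. By Baer's criterion,
$\injdim\cB\leq t+r$.

(ii) Take $P(H)=k$ with trivial action. Then $Q_m\neq0$. Let $M$ be the injective hull of $Q_m$ in
$\cT$, regarded as an atomic object. The spectral sequence is concentrated on $s=0$, and so
$\Ext^m_{\cB}(P,M)=\Hom_{\cT}(Q_m,M)\neq0$.
\end{proof}

\subsection{Component groups}

\begin{lemma}\label{lem:jordan}
There is an integer $c=c(G)$ with the following property. For every subgroup $H$, the group $\pi_0H$ has
an abelian normal subgroup of index at most $c$ which is generated by at most $c$ elements.
\end{lemma}

\begin{proof}
Embed $G$ in $U(n)$. The group $H$ has a finite subgroup which meets every component \cite{BS}. By
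Jordan's theorem, this finite group has an abelian normal subgroup whose index is bounded in terms of $n$.
That subgroup is diagonalizable, so it is generated by $n$ elements. Take its image in $\pi_0H$.
\end{proof}

In the next two proofs we put $F=\pi_0H$, and $A\subseteq F$ is the subgroup given by Lemma
\ref{lem:jordan}. We identify subgroups of finite index in $H$ with subgroups of $F$.

\begin{lemma}\label{lem:upper}
If $K\subseteq H$ is inseparable, then $H_j\Delta(K,H)=0$ for $j>c\,\omega(\cU)+\log_2c$.
\end{lemma}

\begin{proof}
Write $\Phi$ for the Frattini subgroup. Suppose first that $\Phi(F)\not\subseteq K$. If $L$ is a proper
subgroup of $F$, then so is $L\Phi(F)$. The inclusions $L\subseteq L\Phi(F)\supseteq K\Phi(F)$ therefore
contract the open interval between $K$ and $F$, and $\Delta(K,H)$ is acyclic.

Now suppose that $\Phi(F)\subseteq K$. Since $A$ is normal, $\Phi(A)\subseteq\Phi(F)$. The abelian group
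$A/(A\cap K)$ thus has squarefree exponent. It has at most $c$ generators, and its order divides
\[ |F:K|=|F:AK|\cdot|A:A\cap K| . \]
Hence $|F:K|$ has at most $c\,\omega(\cU)+\log_2c$ prime factors, counted with multiplicity. This bounds
the length of a strict flag from $K$ to $H$.
\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that $K\subseteq H$ is inseparable, and that $|H:K|$ is divisible by $m\geq1$ distinct primes
greater than $c$. Then $\injdim\cB\geq m$.
\end{lemma}

\begin{proof}
Let $p$ be one of these primes. The $p$-part $A_p$ of $A$ is a normal Sylow $p$-subgroup of $F$, and it is
not contained in $K$. Choose $A'_p$ minimal among the $K$-invariant subgroups of $A_p$ which properly
contain $K\cap A_p$. Let $A'$ be the product of the $m$ groups $A'_p$, and put $H'=KA'$. Since
$H'\subseteq H$, the inclusion $K\subseteq H'$ is inseparable.

If $K\subseteq L\subseteq H'$, then
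\[ L=K(L\cap A')=K\prod_p(L\cap A'_p). \]
By minimality, each $L\cap A'_p$ is either $K\cap A_p$ or $A'_p$. Every combination of these choices
occurs. The interval from $K$ to $H'$ is therefore a Boolean lattice of rank $m$, and
$H_m\Delta(K,H')=k$.

An element $L$ of the interval is determined by the set of primes dividing $|L:K|$. Hence $N(K,H')$ acts
trivially on the interval, and Proposition \ref{prop:intervals}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
There are at most $c$ primes not exceeding $c$. Lemmas \ref{lem:lower} and \ref{lem:upper} and
Proposition \ref{prop:intervals}(i) thus give
\[ \omega(\cU)-c\;\leq\;\injdim\cB\;\leq\; c\,\omega(\cU)+\log_2c+r . \]
The theorem now follows from Proposition \ref{prop:compare}.
\end{proof}

\end{document}
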